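# The mean dimension of instantons on ℝ⁴, and an Atiyah–Hitchin–Singer formula for amenable coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The space of anti-self-dual $SU(2)$ connections on Euclidean $\mathbb R^4$ with $|F_A|\le d$ has mean dimension exactly $d^2/\pi^2$. We deduce this from a nonlinear index theorem: the local mean dimension at an anti-self-dual connection of bounded curvature equals its index density. The theorem holds for every compact simple structure group, on $\mathbb R^4$ and on every infinite amenable covering of a closed anti-self-dual 4-manifold of positive scalar curvature. The connection need not be periodic, irreducible or non-degenerate.

## 1. Introduction

### Setting

Let $X$ be a connected oriented Riemannian 4-manifold. Let $\Gamma$ be an infinite discrete amenable group acting freely, properly and cocompactly by orientation-preserving isometries, and put $M=X/\Gamma$. We consider two cases:

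- **(E)** $X=\mathbb R^4$ and $\Gamma=\mathbb Z^4$.
- **(P)** $\mathcal R=\mathrm{scal}/3-2W^+$ is positive definite on $\Lambda^+$. This includes anti-self-dual metrics of positive scalar curvature.

Let $G$ be a compact connected Lie group with simple Lie algebra $\mathfrak g$ and dual Coxeter number $h^\vee$. Put $|\xi|^2=-\operatorname{tr}(\mathrm{ad}\,\xi)^2/2h^\vee$. For $SU(n)$ this is $-\operatorname{tr}\xi^2$, and $h^\vee=n$. The Euclidean norm of the curvature is $|F|^2=\sum_{i<j}|F_{ij}|^2$.

Fix a continuous $\Gamma$-invariant family $N$ of Ad-invariant norms on $\Lambda^2_x\otimes\mathfrak g$, constant in case (E). Examples are the Euclidean norm and the operator norm of [MT2]. For $d>0$, let $\mathcal M_d$ be the set of isomorphism classes of anti-self-dual (ASD) connections on principal $G$-bundles over $X$ with $N(F_A)\le d$. By Uhlenbeck's theorem it is compact and metrizable in the topology of smooth convergence, up to gauge, on compact sets. The group $\Gamma$ acts by pull-back.

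Fix a compatible metric, and put $\mathrm{dist}_K(A,B)=\sup_{\gamma\in K}\mathrm{dist}(\gamma^*A,\gamma^*B)$ for $K\subset\Gamma$. Let $\mathrm{Widim}_\epsilon(Z,\mathrm{dist})$ be the least dimension of a finite polyhedron to which $Z$ maps continuously with fibres of diameter at most $\epsilon$. For closed $Z\subset\mathcal M_d$ and a right Følner sequence $K_n$, put
$$\dim(Z:\Gamma)=\lim_{\epsilon\to0}\lim_{n\to\infty}\sup_{g\in\Gamma}\frac{\mathrm{Widim}_\epsilon(Z,\mathrm{dist}_{gK_n})}{|K_n|}.$$
Then $\dim(\mathcal M_d:\Gamma)$ is Gromov's **mean dimension** [G]. The **local mean dimension** [MT1] is
$$\dim_A(\mathcal M_d:\Gamma)=\lim_{\varrho\to0}\dim(\mathbf B_\varrho(A):\Gamma),$$
where $\mathbf B_\varrho(A)$ is the closed $\mathrm{dist}_\Gamma$-ball. Both invariants are the same for an $\mathbb R^k$-action and its restriction to $\mathbb Z^k$ (cf. [MT1, §2.3]).

Let $\Omega$ be a bounded Borel fundamental domain. Define the energy densities
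$$e(A)=\frac1{8\pi^2}\int_\Omega|F_A|^2,\qquad \rho(A)=\lim_n\sup_g\frac1{|K_n|}\sum_{\gamma\in gK_n}e(\gamma^*A),\qquad \rho(d)=\sup_{A\in\mathcal M_d}\rho(A).$$
With $\chi$ the Euler characteristic and $\sigma$ the signature, put
$$\operatorname{ind}(\rho)=4h^\vee\rho-\tfrac12\dim G\,\big(\chi(M)+\sigma(M)\big).$$

### Previous results

Matsuo and Tsukamoto set out to find an infinite-dimensional version of the Atiyah–Hitchin–Singer dimension formula [AHS]. For $X=\mathbb R\times S^3$ and $G=SU(2)$ they proved that the local mean dimension at $A$ is at most $8\rho(A)$. When the curvature bound is strict, they proved equality for periodic $A$ [MT1] and then for non-degenerate $A$ [MT2], leaving the degenerate case open. Tsukamoto [T2] proved the global upper bound $8\rho(d)$. With [MT2], this gives mean dimension $8\rho(d)$ for all but countably many $d$.

To my knowledge, this is the only previously known exact formula in gauge theory. Estimates are known for infinite connected sums of spheres [T1]. The parallel problem for Brody curves was solved in [T3], in terms of an extremal energy density that is not explicit.

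### New results

**Theorem A.** *On $\mathbb R^4$, for every $G$, every $N$ and every $d>0$,*
$$\dim(\mathcal M_d:\mathbb R^4)=4h^\vee\rho(d)=4h^\vee\rho(1)\,d^2.$$
*For the Euclidean norm,*
$$\dim(\mathcal M_d:\mathbb R^4)=\frac{h^\vee d^2}{2\pi^2}.$$

**Theorem B.** *In case (P), for every $d>0$,*
$$\lim_{d'\uparrow d}\operatorname{ind}(\rho(d'))\le\dim(\mathcal M_d:\Gamma)\le\operatorname{ind}(\rho(d)).$$
*In particular $\dim(\mathcal M_d:\Gamma)=\operatorname{ind}(\rho(d))$ for all but countably many $d$.*

**Theorem C.** *In both cases, every ASD connection with $\sup N(F_A)<d$ satisfies*
$$\dim_A(\mathcal M_d:\Gamma)=\operatorname{ind}(\rho(A)).$$

Theorem B covers all the metrics and structure groups of the Atiyah–Hitchin–Singer theorem, and it includes their topological term. For example, any infinite amenable group with $k$ generators is the deck group of a covering of $\#^k(S^1\times S^3)$. For a conformally flat metric of positive scalar curvature, the formula then reads $4h^\vee\rho(d)+(k-1)\dim G$. Theorem C settles the degenerate case left open in [MT2]. We do not decide whether exceptional values of $d$ actually occur in case (P).

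### Method

The proofs on the cylinder use a spectral gap, and the fact that non-flat connections there are irreducible. Both fail on $\mathbb R^4$, where the connections of greatest energy density for the Euclidean norm include abelian ones.

We avoid gauge fixing altogether. The upper bound (§3) iterates a chain homotopy of finite propagation. The lower bound (§4) extracts large cubes from the $L^2$ kernel by a combinatorial argument and detects them by holonomy. In §5 we solve the ASD equation without a spectral gap. In §6 we remove reducibility using the quaternionic symmetry of the obstruction.

## 2. Linear theory

Laplacians are nonnegative. Constants $C$ depend only on the fixed data, including $d$, unless other dependence is indicated.

Fix a bounded connected smooth open set $U$ containing the closed 1-neighbourhood of $\Omega$. Then $S=\{s:sU\cap U\ne\emptyset\}$ is a finite symmetric generating set of $\Gamma$. Write
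$$\Omega_K=K\Omega,\qquad U_K=KU\subset\Omega_{KS},\qquad \partial K=KS\setminus K.$$
Let $1_K$ be multiplication by the indicator of $\Omega_K$, and let $1_\Omega$ be the same for $\Omega$. Using covariant derivatives, put
$$\|a\|_{k,K}=\sup_{\gamma\in K}\|a\|_{L^2_k(\gamma U)},\qquad \|a\|_k=\|a\|_{k,\Gamma}.$$
For $k\ge3$ these norms control products and $C^{k-3}$ norms. We use the metric
$$\mathrm{dist}(A,B)=\sum_{j\ge1}2^{-j}\min\Big(1,\inf_u\|u^*B-A\|_{L^\infty(U_{S^j})}\Big),$$
where $u$ runs over bundle isomorphisms on $U_{S^j}$.

If $Z$ is closed and invariant and $\psi$ is continuous, taking limits of empirical measures gives
$$\lim_n\max_{A\in Z}\frac1{|K_n|}\sum_{\gamma\in K_n}\psi(\gamma^*A)=\max_\mu\int\psi\,d\mu. \tag{2.1}$$
The maximum is over invariant probability measures on $Z$, and is attained by an ergodic one. In particular $\rho(A)=\max_\mu\int e\,d\mu$ over the orbit closure of $A$.

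Let $D=d_A^*\oplus\sqrt2\,d_A^+$ act on adjoint-valued 1-forms, and let $\mathcal D=\begin{pmatrix}0&D^*\\D&0\end{pmatrix}$. For ASD $A$ the Weitzenböck formula is
$$DD^*=\nabla_A^*\nabla_A+(0\oplus\mathcal R). \tag{2.2}$$
Since $X$ is complete and has infinite volume, $D^*$ has no $L^2$ kernel. Let $H_A$ be the $L^2$ kernel of $D$, and $\Pi$ the orthogonal projection onto it.

In Uhlenbeck gauges on small balls, all derivatives of all $A\in\mathcal M_d$ are uniformly bounded. So the following standard facts [CGT, R] hold uniformly in $A$.

- If $\varphi$ is continuous and rapidly decreasing, then $\varphi(\mathcal D)$ maps $L^2$ to every $L^2_k$. Its kernel is bounded with all derivatives and depends continuously on $A$, locally uniformly.
- If $\varphi$ is bounded and $\hat\varphi$ has compact support, then $\varphi(\mathcal D)$ has finite propagation. If also $\varphi=O(x^{-2})$, it gains two derivatives in global, hence in local, Sobolev norms.

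Fix an even function $f$ with $\hat f\in C_c^\infty$, $f(0)=1$, and $0\le f<1$ elsewhere. Define $\varphi_m$ by
$$1-f(x)^{m+1}=x^2\varphi_m(x).$$
By Paley–Wiener, the second fact applies to $\varphi_m$.

Let $\tau_m^+(A)$ and $\tau_m^-(A)$ be the traces of $1_\Omega f(\mathcal D)^m1_\Omega$ on the domain and on the target of $D$. These functions are continuous. As $m\to\infty$, $\tau_m^+$ decreases to $\operatorname{tr}(1_\Omega\Pi1_\Omega)$ and $\tau^-_m$ decreases to $0$. By Dini's theorem, $\tau_m^-\to0$ uniformly.

Put
$$\iota(A)=\operatorname{ind}(e(A)),\qquad q(A,K)=\|1_K\Pi1_K\|_{HS}^2.$$
The next lemma is a form of the $L^2$ index theorem of Atiyah, Connes and Roe.

**Lemma 1.** *For every invariant probability measure $\mu$ and every $m\ge1$,*
$$\int(\tau_m^+-\tau_m^-)\,d\mu=\int\iota\,d\mu=\lim_n\frac1{|K_n|}\int q(A,K_n)\,d\mu.$$

*Proof.* Let $\varphi\ge0$ be even, continuous and rapidly decreasing, with $\varphi(0)=0$. The two blocks of $\varphi(\mathcal D)$ are $Q^*Q$ and $QQ^*$, where $Q$ is an off-diagonal block of $(\operatorname{sgn}\cdot\sqrt\varphi)(\mathcal D)$. By invariance,
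$$\int\|Q1_\Omega\|^2_{HS}=\sum_\gamma\int\|1_{\{\gamma\}}Q1_\Omega\|_{HS}^2=\sum_\gamma\int\|1_\Omega Q1_{\{\gamma^{-1}\}}\|_{HS}^2=\int\|1_\Omega Q\|_{HS}^2.$$
By linearity, the averaged supertrace of an even rapidly decreasing function of $\mathcal D$ depends only on the value of the function at $0$.

Take $e^{-tx^2}$ and let $t\to0$. The local index theorem [BGV] applies uniformly. For coefficients in a Euclidean bundle $E$ with ASD connection, the index form integrates over $\Omega$ to
$$-2\int_\Omega p_1(E)-\frac{\operatorname{rk}E}2(\chi+\sigma)=\frac1{4\pi^2}\int_\Omega|F_E|^2_{HS}-\frac{\operatorname{rk}E}2(\chi+\sigma); \tag{2.3}$$
see [AHS]. For the adjoint bundle this is $\iota$, which proves the first equality.

Letting $m\to\infty$ gives $\int\iota=\sum_\gamma\int\|1_\Omega\Pi1_{\{\gamma\}}\|^2_{HS}$. In $\int q(A,K_n)/|K_n|$ the same terms appear with weights $|K_n\cap K_n\gamma^{-1}|/|K_n|$, which tend to $1$. ∎

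The same proof applies to any compact invariant family of Euclidean bundles with ASD connections, with (2.3) in place of $\iota$.

**Lemma 2.** *Let $K'\subset K$ be finite and $0<\kappa\le1$. The set $\{f(\mathcal D)w:\|w\|_{L^2}\le|K|^{1/2}\}$ can be partitioned into at most*
$$\exp\big(C|K|+C\kappa^{-1/10}|K'|\big)$$
*classes, each of diameter at most $1$ in $\|\cdot\|_{4,K}$ and at most $\kappa$ in $\|\cdot\|_{4,K'}$.*

*Proof.* For $a$ in this set, put $n_\gamma=1+\lfloor\|a\|_{L^2_{84}(\gamma U)}\rfloor$. Then $\sum_{\gamma\in K}n_\gamma\le C|K|$, so there are at most $2^{C|K|}$ possible sequences $(n_\gamma)$.

By the Birman–Solomyak entropy estimate [ET, §3.3], for $t\le1$ the unit ball of $L^2_{84}(\gamma U)$ is covered by $\exp(Ct^{-1/20})$ sets of $L^2_4$-diameter $t$. For a fixed sequence, the logarithm of the number of classes needed is therefore at most
$$C\sum_Kn_\gamma^{1/20}+C\sum_{K'}(n_\gamma/\kappa)^{1/20}.$$
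Finally, $(n/\kappa)^{1/20}\le n+\kappa^{-1/10}$. ∎

## 3. The upper bound

Let $Z\subset\mathcal M_d$ be closed and invariant. Let $\mathsf H(\epsilon)$ be the limit of $|K_n|^{-1}$ times the logarithm of the number of sets of $\mathrm{dist}_{K_n}$-diameter at most $\epsilon$ needed to cover $Z$. The Lindenstrauss–Weiss inequality states that
$$\dim(Z:\Gamma)\le\liminf_{\epsilon\to0}\frac{\mathsf H(\epsilon)}{\log(1/\epsilon)}.$$
See [LW, Theorem 4.2], and [Li] for general amenable groups.

**Proposition 3.** *Let $I=\max_\mu\int\iota\,d\mu$, over invariant probability measures on $Z$. Then $\limsup_{\epsilon\to0}\mathsf H(\epsilon)/\log(1/\epsilon)\le I$. Hence $\dim(Z:\Gamma)\le I$.*

*Proof.* For $A\in Z$, let $\mathcal B(A,r,K)$ be the set of $B\in Z$ that are isomorphic over $U_K$ to some $A+a$ with $\|a\|_{4,K}\le r$.

*Step 1: an initial cover.* We claim that $Z$ is covered by $e^{C(r)|K|}$ sets $\mathcal B(\cdot,r,K)$.

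Use Uhlenbeck gauges on a fixed invariant, locally finite cover by small balls. Over $U_K$, a connection is described by $O(|K|)$ connection matrices and transition functions, each lying in a fixed $C^6$-precompact set. If the data of two connections are close, the resulting local isomorphisms nearly agree on overlaps. Average them with a partition of unity in a faithful unitary representation, and project to the nearest point of $G$. This gives an isomorphism over $U_K$ under which the connections are close, uniformly in $K$. The claim follows.

*Step 2: linearization.* Fix a small $\theta>0$, and choose $m$ with $\tau^-_{2m}\le\theta^3$. Put $K'=KS^R$, where $R$ is so large that the operators below, evaluated on $U_K$, see only the interior of $\Omega_{K'}$.

Let $A+a$ represent a point of $\mathcal B(A,r,K')$. By (2.2), on $U_K$ we have
$$a=f(\mathcal D)^{m+1}a+d_Au+2d_A^*\varphi_m(\mathcal D)d_A^+a,\qquad u=\varphi_m(\mathcal D)d_A^*a.$$
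Here $\|u\|_{5,K}\le C_\theta r$ and $d_A^+a=-(a\wedge a)^+$. The gauge transformation $e^u$ removes $d_Au$ up to a quadratic error. So for $r\le r_0(\theta)$, the connection is isomorphic over $U_K$ to $A+a'$, where
$$\|a'\|_{4,K}\le1,\qquad \|a'-f(\mathcal D)Qa\|_{4,K}\le C_\theta r^2\le\theta r,\qquad Q=f(\mathcal D)^m1_{K'}. \tag{3.1}$$

*Step 3: counting.* Let $k$ be the number of eigenvalues of $Q^*Q$ exceeding $\theta^2$. The polynomial $x+\theta^{-2}(x-x^2)$ is nonnegative on $[0,1]$ and at least $1$ on $[\theta^2,1]$. We have $\operatorname{tr}Q^*Q=\sum_{K'}\tau^+_{2m}(\gamma^*A)$. By finite propagation, $\operatorname{tr}(Q^*Q)^2\ge\sum_K\tau^+_{4m}(\gamma^*A)$. Thus
$$k\le\sum_{\gamma\in K}\psi(\gamma^*A)+C_\theta|K'\setminus K|,\qquad \psi=\tau_{2m}^++\theta^{-2}(\tau_{2m}^+-\tau_{4m}^+).$$
Lemma 1 gives $\int\psi\,d\mu\le I+2\theta$ for every $\mu$. By (2.1), $k\le(I+3\theta)|K|$ for all $A\in Z$, once $K$ is far enough along any given Følner sequence.

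Since $\|1_{K'}a\|_{L^2}\le r|K'|^{1/2}$, the forms $Qa$ lie in at most $(3/\theta)^k$ balls of $L^2$-radius $2\theta r|K'|^{1/2}$. Apply Lemma 2, rescaled, to each ball, and use (3.1). We find that $\mathcal B(A,r,KS^R)$ is covered by
$$(3/\theta)^{(I+3\theta)|K|}e^{C|K|}$$
sets $\mathcal B(\cdot,C_0\theta r,K)$. Here $C$ and $C_0$ are independent of $\theta$. Indeed, moving the centre changes the Sobolev norms by a bounded factor, because $\|a'\|_{4,K}\le1$.

*Step 4: iteration.* Take $\theta<1/C_0$. Each sequence $K_nS^i$ is Følner, so we may start from Step 1 and apply Step 3 any fixed number $j$ of times. A further fixed enlargement of $K_n$ accounts for the tail of the series defining dist. We obtain
$$\mathsf H\big(C(C_0\theta)^jr_0\big)\le C(r_0)+j\big((I+3\theta)\log(3/\theta)+C\big).$$
Divide by $j\log(1/C_0\theta)$, let $j\to\infty$, and then let $\theta\to0$. ∎

## 4. Cubes of approximate solutions

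We need four lemmas. A subset of $\Gamma$ is called connected if it is connected in the graph with edges $\{\gamma,\gamma s\}$, $s\in S$.

**Lemma 4.** *For each $\eta>0$ there is $k$ such that every finite $K\subset\Gamma$ is a disjoint union of connected tiles $T_j$ with*
$$|T_j|\le k,\qquad \sum_j|\partial T_j|\le\eta|K|+|S||\partial K|.$$

*Proof.* We use the standard random partition (cf. [BLPS]). Choose a finite $T$ with $|Ts\triangle T|\le\eta|T|/|S|$ for all $s\in S$. Give the elements of $\Gamma$ independent uniform labels. Assign each $\gamma$ to the $g$ of least label such that $\gamma\in gT$.

Then $\gamma$ and $\gamma s$ receive different assignments with probability at most $\eta/|S|$. So some outcome separates at most $\eta|K|$ pairs $(\gamma,\gamma s)$ with $\gamma\in K$. Take the connected components of the resulting classes in $K$. ∎

For a path $c$ starting at $x$, let $\int_ca$ denote the integral of $a$ along $c$ after parallel transport back to $x$.

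**Lemma 5.** *For each finite connected $T$ there are a constant $C_T$ and a finite family of paths in $U_T$ with a common initial point, with the following properties. All but at most $C|\partial T|$ of the paths are loops. For all $A\in\mathcal M_d$ and $a\in H_A$,*
$$\|a\|_{L^\infty(\Omega_T)}\le C_T\max_c\Big|\int_ca\Big|+\tfrac12\|a\|_{L^\infty(U_T)}.$$

*Proof.* Let $O$ be the open $\frac12$-neighbourhood of $\Omega_T$. Its boundary lies in $\Omega_{\partial T}$, so it has a $\delta$-net with at most $C\delta^{-4}|\partial T|$ points. Here $\delta<1/4$ will be chosen independently of $T$. Fix $x\in\Omega_T$. Take a path from $x$ to each net point, together with the first $n$ members of a $C^1$-dense sequence of loops at $x$ in $U_T$.

Suppose the inequality fails for every $n$, with $C_T=n$. Normalize and pass to a limit. This gives $A\in\mathcal M_d$ and a solution of $Da=0$ on $U_T$ with $|a|\le1$ and $\sup_{\Omega_T}|a|\ge\frac12$, all of whose listed integrals vanish.

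The loop conditions give $a=d_Au$ with $u(x)=0$. The other conditions say that $u$ vanishes on the net, so $|u|\le\delta$ on $\partial O$. Since $d_A^*d_Au=0$, the maximum principle gives $|u|\le\delta$ on $O$. Interior estimates then give $|a|\le C\delta$ on $\Omega_T$. This is a contradiction for small $\delta$. ∎

The next lemma is the multivalued Sauer–Shelah lemma (cf. [HL]), with Pajor's method of proof. Let $\Sigma\subset\{0,\dots,k\}^n$ with $k\ge1$. Say that $\Sigma$ *shatters* a set $J$ of coordinates, with integer thresholds $(h_i)_{i\in J}$, if every pattern of the alternatives $y_i\le h_i$ and $y_i>h_i$, for $i\in J$, occurs in $\Sigma$.

**Lemma 6.** *A nonempty $\Sigma$ shatters some $(J,h)$ with $|\Sigma|\le2^nk^{|J|}$.*

*Proof.* It suffices to show that $\Sigma$ shatters at least $|\Sigma|$ pairs, counting the empty pair. Use induction on $|\Sigma|$. Split $\Sigma$ into nonempty parts $\{y_i\le h\}$ and $\{y_i>h\}$. A pair involving $i$ has $h_i<h$ if the first part shatters it, and $h_i>h$ if the second does. So a pair shattered by both parts omits $i$. Adjoining $(i,h)$ to it gives a pair shattered by $\Sigma$ and by neither part. Hence the number of shattered pairs is superadditive. ∎

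The last lemma is an elementary variant of Pasynkov's theorem on light maps. It lets us discard a framing at a bounded cost in dimension, whatever the stabilizers are. Let $G$ act on $G^p$ by conjugation.

**Lemma 7.** *There is a continuous map $\pi:G^p\to\mathbb R^{\dim G+1}$ with the following property. For each $\epsilon_1>0$ there is $\epsilon_2>0$ such that a connected subset of a fibre of $\pi$ has diameter less than $\epsilon_1$ whenever its image in $G^p/G$ has diameter at most $\epsilon_2$.*

*Proof.* Embed $G^p$ in a Euclidean space and put $k=\dim G^p+1$. Let $\pi$ range over polynomial maps of degree at most $k$. Consider the tuples $(\pi,y,g_1,\dots,g_k)$ for which $y,g_1y,\dots,g_ky$ are distinct and have the same $\pi$-value. By interpolation, these form a manifold whose dimension differs from that of the space of polynomial maps by
$$\dim G^p+k\dim G-k(\dim G+1)=-1.$$
So for almost every $\pi$, each orbit meets each fibre in a finite set. If the conclusion failed, a Hausdorff limit of counterexamples would be a nontrivial continuum inside such a finite set. ∎

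**Proposition 8.** *For each $\eta\in(0,1)$ there is $\delta\in(0,1)$, and for each $r\in(0,\delta)$ there is $\epsilon>0$, such that the following holds.*

*Let $A\in\mathcal M_d$, let $K$ be finite, and let $0<\kappa\le\delta$. There is a continuous family $a_z$, $z\in[0,1]^J$, in a finite-dimensional space of smooth 1-forms compactly supported in $U_{KS}$, with*
$$\|a_z\|_4\le C,\qquad\|d_A^+a_z\|_3\le C\kappa, \tag{4.1}$$
*and with the following property. Suppose $B_z\in\mathcal M_d$ is a continuous family, represented over $U_K$ by a $C^0$-continuous family satisfying $|B_z-A-ra_z|\le\delta r$. Then*
$$\mathrm{Widim}_\epsilon(\{B_z\},\mathrm{dist}_K)\ge q(A,K)-C\eta|K|-C\kappa^{-1/10}|\partial K|. \tag{4.2}$$
*The constants $C$ do not depend on $\eta$.*

*Proof.* *Step 1: many bounded solutions.* The operator $\Pi1_K\Pi$ has spectrum in $[0,1]$ and trace at most $C|K|$. Its square has trace $q(A,K)$. So the span $V$ of its eigenvectors with eigenvalue at least $\eta$ satisfies
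$$\dim V\ge q(A,K)-C\eta|K|.$$

Let $t\in(0,1/e)$, to be fixed in terms of $\eta$. The $L^2$ ball of radius $|K|^{1/2}$ in $V$ contains at least $t^{-\dim V}$ points that are $t|K|^{1/2}$-separated. They are $ct\sqrt\eta$-separated in $L^\infty(\Omega_K)$.

Since $f(\mathcal D)$ fixes $V$, we can apply Lemma 2 to $\partial K\subset KS$. Take the class containing the most points, and subtract one of those points from all of them. This gives a finite set $\Sigma\subset H_A$ with the same separation and
$$\|a\|_{4,KS}\le1,\quad\|a\|_{4,\partial K}\le\kappa\quad(a\in\Sigma),$$
$$\log|\Sigma|\ge\dim V\log(1/t)-C|K|-C\kappa^{-1/10}|\partial K|. \tag{4.3}$$

*Step 2: a cube.* Tile $K$ by Lemma 4. Each tile is a translate, by an element of $K$, of one of finitely many shapes. Use the translated paths of Lemma 5, and choose a frame at each base point.

The components of the path integrals are linear functionals $\ell_1,\dots,\ell_n$, with $n\le C_\eta|K|$ and $|\ell_i|\le C_\eta$ on $\Sigma$. Taking the maximum over tiles in Lemma 5 gives
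$$\|a\|_{L^\infty(\Omega_K)}\le C_\eta\max_i|\ell_i(a)|+C\|a\|_{4,\partial K}.$$
Require $\delta\ll t\sqrt\eta$. Then distinct members of $\Sigma$ differ by at least $t'=c_\eta t$ in some $\ell_i$. Hence $a\mapsto(\lfloor\ell_i(a)/t'\rfloor)_i$ is injective on $\Sigma$.

Keep a largest class of these integer vectors modulo 2, and apply Lemma 6. We get a shattered set $J'$ with
$$\log|\Sigma|\le|J'|\log(1/t)+C_\eta|K|.$$
Fix $t$ with $(C_\eta+C)/\log(1/t)\le\eta$. Let $J$ be obtained from $J'$ by deleting the coordinates that do not come from loops. By (4.3) and Lemmas 4 and 5,
$$|J|\ge q(A,K)-C\eta|K|-C\kappa^{-1/10}|\partial K|. \tag{4.4}$$

Assign to each vertex of $[0,1]^J$ an element realizing its pattern, and interpolate multilinearly. Because the parities agree, values of $\ell_i$ on the opposite faces $z_i=0$ and $z_i=1$ differ by at least $t'$.

Finally multiply by $\sum_{\gamma\in KS}\psi_\gamma$, where $(\psi_\gamma)$ is an invariant partition of unity subordinate to $(\gamma U)$. This cutoff equals $1$ on $U_K$, and its derivative is supported in $U_{\partial K}$. The resulting family $a_z$ satisfies (4.1).

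*Step 3: the width.* Let $y_j(z)\in G^{p_j}$ be the tuple of holonomies of $B_z$ along the loops of the $j$-th tile, in the chosen frame. For each such loop,
$$\mathrm{hol}_c(A)^{-1}\mathrm{hol}_c(B_z)=\exp\Big(-r\int_ca_z+O\big(C_\eta(\delta r+r^2)\big)\Big).$$
Fix $\delta$ small compared with $t'/C_\eta$. Then for $z,z'$ on opposite faces, some $y_j(z)$ and $y_j(z')$ are at distance at least $rt'/2$.

For each shape, the holonomy map $\mathcal M_d\to G^p/G$ is uniformly continuous. Apply Lemma 7 with $\epsilon_1=rt'/2$. Choose $\epsilon$ so that $\mathrm{dist}_K\le\epsilon$ forces distance at most $\epsilon_2$ in each $G^{p_j}/G$. This $\epsilon$ depends only on $\eta$ and $r$.

Let $\Phi$ map $\{B_z\}$ to a polyhedron $Y$ with fibres of diameter at most $\epsilon$. Consider
$$z\longmapsto\big(\Phi(B_z),(\pi(y_j(z)))_j\big).$$
By our choices, no component of a fibre of this map meets two opposite faces. So each fibre has a neighbourhood that is a finite disjoint union of open sets, none of which meets two opposite faces.

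Pull back a fine open cover of the target whose multiplicity is at most its dimension plus one, and split the members accordingly. Lebesgue's covering theorem says that an open cover of $[0,1]^J$ in which no member meets opposite faces has multiplicity at least $|J|+1$. Hence
$$|J|\le\dim Y+(\dim G+1)\cdot\#\{\text{tiles}\}.$$
As $\Gamma$ is infinite, the number of tiles is at most $\sum_j|\partial T_j|$. With (4.4) and Lemma 4, this proves (4.2). ∎

## 5. Solving the equation

In case (P), put $\|\alpha\|_{\rm I}=\|\alpha\|_4$ for 1-forms and $\|\xi\|_{\rm II}=\|\xi\|_3$ for self-dual forms.

In case (E) we adapt the Green-function norms of Taubes [Ta] and Donaldson [D], adding a potential where the connection is irreducible. Fix a ball $U_0$ centred at $0$ and a number $\nu>0$. For $y\in\mathbb Z^4$ put
$$\lambda(B,y)=\inf_u\frac{\int_{y+U_0}|\nabla_Bu|^2}{\int_{y+U_0}|u|^2},$$
where $u$ runs over sections of the adjoint bundle, with no boundary condition. The function $\sqrt\lambda$ is Lipschitz in $B$ for the $L^\infty$ norm. Call $y$ an **anchor** of $B$ if $\lambda(B,y)>\nu$.

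Given a set $Y$ of anchors, put $\mathsf V=\nu'\sum_{y\in Y}1_{y+U_0}$, where $\nu'>0$ is fixed in the next proof. Let $\mathcal G$ be the minimal positive Green operator of $\Delta+\mathsf V$. Define
$$\|\alpha\|_{\rm I}=\|\alpha\|_4+\big\|\mathcal G|\alpha|^2\big\|_{L^\infty}^{1/2},\qquad\|\xi\|_{\rm II}=\|\xi\|_3+\big\|\mathcal G|\xi|\big\|_{L^\infty}.$$
Constants in this section may depend on $U_0$ and $\nu$, but not on $Y$.

**Lemma 9.** *In case (P), let $B\in\mathcal M_d$. In case (E), let $B=A+b$ with $A\in\mathcal M_d$, $b$ smooth and $\|b\|_4\le1$, and let $Y$ be a set of anchors of $B$. There are uniform constants $c,C>0$ with the following property. If $\alpha$ is smooth and*
$$\|F_B^+\|_{\rm II},\ \|\alpha\|_{\rm I},\ \|F^+(B+\alpha)\|_{\rm II}\le c,$$
*then there is a smooth ASD connection $B+\alpha+\beta$ with*
$$\|\beta\|_4\le C\|F^+(B+\alpha)\|_{\rm II}.$$
*The form $\beta$ varies continuously when $\alpha$ varies in a finite-dimensional space of compactly supported forms.*

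*Proof.* In both cases $\|[\alpha\wedge\alpha']^+\|_{\rm II}\le C\|\alpha\|_{\rm I}\|\alpha'\|_{\rm I}$. Suppose $d_B^+$ has a right inverse of the form $\mathcal P\xi=d_B^*\phi$, with $\|\mathcal P\xi\|_{\rm I}\le C\|\xi\|_{\rm II}$. The contraction principle then solves
$$\xi=-F^+(B+\alpha)-[\alpha\wedge\mathcal P\xi]^+-(\mathcal P\xi\wedge\mathcal P\xi)^+,$$
and we take $\beta=\mathcal P\xi$. It is smooth because the equation for $\phi$ is semilinear elliptic. It remains to construct $\mathcal P$.

In case (P), we have $2d_B^+d_B^*=\nabla_B^*\nabla_B+\mathcal R$ with $\mathcal R$ uniformly positive. By Kato's inequality this operator has a bounded inverse on $L^\infty$. Interior estimates then give $\mathcal P$.

In case (E), let $0<\varepsilon\le1$, and let $\phi$ be the bounded solution of $(\nabla_B^*\nabla_B+\varepsilon)\phi=\xi$. Then
$$(\Delta+\mathsf V+2\varepsilon)|\phi|^2+2|\nabla_B\phi|^2=2\langle\xi,\phi\rangle+\mathsf V|\phi|^2.$$
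All the functions involved are bounded. Apply $\mathcal G_\varepsilon=(\Delta+\mathsf V+2\varepsilon)^{-1}$, which is dominated by $\mathcal G$:
$$|\phi|^2+2\mathcal G_\varepsilon|\nabla_B\phi|^2\le2\|\phi\|_{L^\infty}\|\xi\|_{\rm II}+\mathcal G_\varepsilon(\mathsf V|\phi|^2). \tag{5.1}$$

Take $\nu'$ so small that $\mathsf V\le1$, and fix $x$. If $x\notin y+3U_0$, Harnack's inequality shows that the values of the kernel $\mathcal G_\varepsilon(x,\cdot)$ on $y+U_0$ are uniformly comparable. Since $\Lambda^+$ is trivial and flat, the anchor condition gives
$$\int_{y+U_0}\mathcal G_\varepsilon(x,\cdot)|\phi|^2\le C\int_{y+U_0}\mathcal G_\varepsilon(x,\cdot)|\nabla_B\phi|^2.$$
For the boundedly many other $y$, use $\mathcal G_\varepsilon(x,x')\le C|x-x'|^{-2}$. Summing over $y$,
$$\mathcal G_\varepsilon(\mathsf V|\phi|^2)\le C\nu'\big(\mathcal G_\varepsilon|\nabla_B\phi|^2+\|\phi\|_{L^\infty}^2\big).$$
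Fix $\nu'$ with $C\nu'\le\frac12$. Then (5.1) and interior estimates give
$$\|\phi\|_5+\big\|\mathcal G_\varepsilon|\nabla_B\phi|^2\big\|_{L^\infty}^{1/2}\le C\|\xi\|_{\rm II}.$$

Let $\varepsilon\to0$, taking local weak limits along one fixed ultrafilter so that the limit is linear in $\xi$. Since $\mathcal G_\varepsilon\uparrow\mathcal G$, we obtain a solution of $\nabla_B^*\nabla_B\phi=\xi$ satisfying the same bound with $\mathcal G$. Finally,
$$2d_B^+d_B^*\phi=\xi+F_B^+\cdot\phi,\qquad\|F_B^+\cdot\phi\|_{\rm II}\le Cc\|\xi\|_{\rm II}.$$
For small $c$, a Neumann series gives $\mathcal P$. ∎

We estimate $\mathcal G$ by barriers. Let $\zeta\ge0$ and $m\ge0$. Suppose that $w$ is Lipschitz and compactly supported, and that $\Delta w\ge\zeta-m1_{U_0}$ weakly. If the supports of the translates $w(\cdot-y)$, $y\in Y$, have multiplicity at most $k$, then
$$\mathcal G\Big(\sum_{y\in Y}\zeta(\cdot-y)\Big)\le2k\|w\|_{L^\infty}+m/\nu'. \tag{5.2}$$
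Indeed, $\sum_yw(\cdot-y)+k\|w\|_{L^\infty}+m/\nu'$ is a nonnegative supersolution.

**Proposition 10.** *Let $A$ be ASD with $\sup N(F_A)<d$, and let $\mu$ be an invariant probability measure on its orbit closure. In case (E), assume that for some $U_0$ and $\nu$, $\mu$-almost every connection has an anchor. Then $\dim_A(\mathcal M_d:\Gamma)\ge\int\iota\,d\mu$.*

*Proof.* Fix $\varrho>0$ and $\eta\in(0,1)$, and take $\delta$ from Proposition 8.

*Case (P).* Fix small $\kappa$ and $r$. For large $n$, Lemma 1 gives $A'$ in the orbit closure with
$$q(A',K_n)\ge\Big(\int\iota\,d\mu-\eta\Big)|K_n|.$$
Apply Proposition 8 to $A'$ and $K=K_n$. Choose $g$ so that, in a suitable gauge near $\overline{U_{KS}}$, the connection $g^*A$ is very close to $A'$. We require that $|g^*A-A'|\le\delta r/2$ there, and that (4.1) holds for $g^*A$ with doubled constants. Then
$$\|F^+(g^*A+ra_z)\|_3\le C(r\kappa+r^2).$$
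Lemma 9 gives ASD connections $B_z=g^*A+ra_z+\beta_z$ with $\|\beta_z\|_4\le C(r\kappa+r^2)$.

If $\kappa$ and $r$ are small, independently of $n$, then $|\beta_z|\le\delta r/2$ and $B_z\in\mathbf B_\varrho(g^*A)\subset\mathcal M_d$. The strict curvature bound is used here. So (4.2) bounds $\mathrm{Widim}_\epsilon(\mathbf B_\varrho(A),\mathrm{dist}_{gK_n})$ from below, with $\epsilon$ independent of $n$. Letting $n\to\infty$,
$$\dim(\mathbf B_\varrho(A):\Gamma)\ge\int\iota\,d\mu-C\eta. \tag{5.3}$$

*Case (E).* Take a large integer $L$ and put $\kappa=L^{-5}$. By invariance and the hypothesis, a given lattice cube of side $L$ contains no anchor with probability at most $\eta$, if $L$ is large.

Divide $K_n=[0,nL)^4\cap\mathbb Z^4$ into cubes of side $L$. Let $K(A')$ be the union of those that contain an anchor of $A'$. We have
$$q(A',K(A'))\ge q(A',K_n)-C|K_n\setminus K(A')|.$$
Averaging and using Lemma 1, for large $n$ we find $A'$ such that $K=K(A')$ satisfies
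$$q(A',K)\ge\Big(\int\iota\,d\mu-C\eta\Big)|K_n|,\qquad\kappa^{-1/10}|\partial K|\le CL^{-1/2}|K_n|.$$

Let $Y$ consist of one anchor from each cube of $K$. Choose $a_z$ and $g$ as before, with $g^*A$ so close to $A'$ that these points are also anchors of $g^*A$.

Let $\zeta$ be the indicator of the ball of radius $3L$ about $0$. Put $m=\int\zeta/\operatorname{vol}U_0$ and $w=\Delta^{-1}(\zeta-m1_{U_0})$. By Newton's theorem $w$ is supported in that ball, and $|w|\le CL^4$. The translates by $Y$ have bounded multiplicity and cover $U_{KS}$. So (5.2) gives $\mathcal G1_{U_{KS}}\le CL^4$. Therefore
$$\|ra_z\|_{\rm I}\le CL^2r,\qquad\|F^+(g^*A+ra_z)\|_{\rm II}\le C(r/L+L^4r^2).$$
Choose first $L$ large and then $r$ small, independently of $n$. Lemma 9 and Proposition 8 give (5.3) as before.

In both cases, let $\eta\to0$ and then $\varrho\to0$. ∎

## 6. Creating anchors on ℝ⁴

Throughout this section $X=\mathbb R^4$. Let $\mathfrak z$ be the Lie algebra of $A$-parallel sections of the adjoint bundle. Put $\mathcal Z=(\Lambda^0\oplus\Lambda^+)\otimes\mathfrak z$, with constant forms. Call $A$ **Liouville** if every bounded solution of $\nabla_A^*\nabla_Au=0$ lies in $\mathfrak z$.

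**Lemma 11.** *Let $A$ lie in the support of an ergodic measure, and be generic for it along the cubes $[-n,n]^4$. Then $A$ is Liouville.*

*Proof.* For a bounded solution $u$, the function $|u|^2$ is bounded and subharmonic. Its averages over large balls therefore converge to its supremum. So the supremum norm is a Hilbert norm on the space of bounded solutions.

Take orthonormal solutions $u_1,\dots,u_k$. Their pointwise Gram matrix $\mathsf G(x)$ is at most the identity, and the averages of $k-\operatorname{tr}\mathsf G$ tend to $0$. The return times of $A$ to any of its neighbourhoods have positive density. So there are $x_n\in\mathbb Z^4$ with
$$x_n^*A\to A,\qquad\int_{x_n+\Omega}(k-\operatorname{tr}\mathsf G)\to0.$$
The translated sections subconverge to solutions $v_i$ for $A$, with $|v_i|\le1$, that are orthonormal at some point. The strong maximum principle gives $|v_i|\equiv1$, and hence $\nabla_Av_i=0$. Thus $k\le\dim\mathfrak z$. ∎

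Let $\dot H$ be the completion of $C_c^\infty$ in the norm $\|\nabla_A\phi\|_{L^2}=\|D^*\phi\|_{L^2}$. The Kato and Sobolev inequalities give $\dot H\subset L^4$. Also $D^*\dot H=H_A^\perp$. By duality,
$$\|a-\Pi a\|_{L^2}\le C\|Da\|_{L^{4/3}}\qquad(a\in C_c^\infty). \tag{6.1}$$
If $A$ is Liouville, then
$$\phi\in L^\infty\ \text{and}\ D^*\phi\in L^2\quad\Longrightarrow\quad\phi\in\dot H+\mathcal Z. \tag{6.2}$$
To see this, choose $\phi_0\in\dot H$ with $D^*(\phi-\phi_0)\in H_A$. By (2.2), $\phi-\phi_0$ is harmonic. It lies in $L^\infty+L^4$, so it is bounded by the mean value inequality, and hence parallel.

The obstruction to deforming $A$ is the hyperkähler moment map
$$\mathbf m(a)\in(\Lambda^+\otimes\mathfrak z)^*,\qquad\mathbf m(a)(\phi)=\langle(a\wedge a)^+,\phi\rangle_{L^2}.$$

**Lemma 12.** *If $\rho(A)>0$, there is $a\in H_A$ such that $\mathbf m(a)=0$ and $[z,a]\ne0$ for all nonzero $z\in\mathfrak z$. For any such $a$, the derivative $d\mathbf m_a$ restricted to $H_A$ is surjective.*

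*Proof.* *Step 1: each nonzero $z\in\mathfrak z$ acts on $H_A$ with infinite rank.* Let $E$ be the image of $\mathrm{ad}\,z$. It is a parallel subbundle on which $\mathrm{ad}\,z$ is injective.

In each fibre, the subalgebra generated by $[z,\mathfrak g]$ is normalized by $[z,\mathfrak g]$ and by the centralizer of $z$. It is therefore an ideal, and so equals $\mathfrak g$. Hence the centralizer of $z$ acts faithfully on $[z,\mathfrak g]$. The curvature takes values in this centralizer, so $|F_E|\ge c|F_A|$. Thus $E$ has positive energy density.

Apply Lemma 1 to the orbit closure of $E$, with a measure of positive mean energy. Together with Poincaré recurrence, it gives a limit $E'=\lim x_n^*E$, with $x_n\to\infty$, that carries a nonzero $L^2$ solution of $Da'=0$.

Cut $a'$ off between radii $R$ and $2R$. The $L^{4/3}$ norm of the error is at most $C\|a'\|_{L^2(|x|\ge R)}$. Fix $R$ large, transplant the cut-off form to $E$ near $x_n$, and normalize. By (6.1), this gives a weakly null sequence of unit vectors whose projections to the $E$-valued part of $H_A$ have norm at least $\frac12$. So that part is infinite-dimensional.

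*Step 2: cancelling the moment map.* Let $I_1,I_2,I_3$ be the complex structures of the standard self-dual forms $\omega_1,\omega_2,\omega_3$. The equation $Da=0$ says that $a,I_1a,I_2a,I_3a$ are all $d_A^*$-closed. So the compact group $\operatorname{Aut}(A)\times Sp(1)$ acts orthogonally on $H_A$. Up to a nonzero constant,
$$\mathbf m(a)(\omega_i\otimes z)=\langle I_i[z,a],a\rangle_{L^2}.$$
Replacing $a$ by $I_ja$ preserves this expression if $j=i$, and changes its sign otherwise. Hence
$$\mathbf m(a)+\mathbf m(I_1a)+\mathbf m(I_2a)+\mathbf m(I_3a)=0. \tag{6.3}$$

The group acts fibrewise, and the fibres are isomorphic representations. So only finitely many irreducible types occur in $H_A$. Let $W_0$ be the sum of one copy of each type of infinite multiplicity. By Step 1, $\mathfrak z$ acts faithfully on $W_0$. A basis of $W_0$ therefore gives a vector $v\in W=W_0^{\oplus\dim W_0}$ that is annihilated by no nonzero $z$.

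Embed $W^{\oplus4}$ isometrically and equivariantly in $H_A$, and take $a=(v,I_1v,I_2v,I_3v)$. The map $\mathbf m$ is additive over orthogonal invariant subspaces, so (6.3) gives $\mathbf m(a)=0$.

*Step 3: surjectivity.* Up to a constant, the adjoint of $d\mathbf m_a$ sends $\sum\omega_i\otimes z_i$ to $\sum I_i[z_i,a]\in H_A$. The cross terms in the squared norm of this vector are multiples of $\mathbf m(a)(\omega_k\otimes[z_i,z_j])$, which vanish. So the squared norm is $\sum\|[z_i,a]\|^2$, and the adjoint is injective. ∎

Let $\mathcal Y$ be the Banach space of sections of the target of $D$ with norm $\sum_\gamma\|\xi\|_{L^2_3(\gamma U)}$. It embeds in $L^1\cap L^\infty$.

**Lemma 13.** *Let $A$ be Liouville with $\rho(A)>0$, and let $\delta>0$. There are $U_0$ and $\nu$ such that, for every $\varepsilon>0$, some smooth compactly supported $b$ satisfies*
$$\|b\|_4<\delta,\qquad\lambda(A+b,0)>3\nu,\qquad\|F^+(A+b)\|_{\mathcal Y}<\varepsilon.$$

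*Proof.* Let $\mathcal Y_0\subset\mathcal Y$ be the annihilator of $\mathcal Z$, a closed subspace of finite codimension. Let
$$\mathcal X=\{b\in L^2_4(\mathbb R^4):Db\in\mathcal Y_0\},$$
with the graph norm. The map $D:\mathcal X\to\mathcal Y_0$ has kernel $H_A$. It also has a bounded right inverse: since $\mathcal Y\subset L^{4/3}$, we can solve $DD^*\phi=\xi$ in $\dot H$ and take $b=D^*\phi$.

*Step 1: $C_c^\infty$ is dense in $\mathcal X$.* Suppose $(\psi,\phi)\in L^2\oplus L^\infty$ annihilates $(b,Db)$ for all $b\in C_c^\infty$. Then $D^*\phi=-\psi$. By (6.2), $\phi=\phi_0+z$ with $\phi_0\in\dot H$ and $z\in\mathcal Z$. For $b\in\mathcal X$ we get
$$\langle Db,\phi\rangle=\langle Db,\phi_0\rangle=\langle b,D^*\phi_0\rangle=-\langle b,\psi\rangle.$$
By Hahn–Banach, each $b\in\mathcal X$ has approximants $b_n\in C_c^\infty$ with $b_n\to b$ in $L^2$ and $Db_n\to Db$ in $L^1$.

The compactly supported forms $f(\mathcal D)b_n$ then converge to $f(\mathcal D)b$ in $\mathcal X$. The remainder $b-f(\mathcal D)b=D^*\varphi_0(\mathcal D)Db$ has summable local $L^2_4$ norms, so it too is a limit of forms in $C_c^\infty$.

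*Step 2: exact solutions.* We use Kuranishi's method. Let $\mathrm{pr}:\mathcal Y\to\mathcal Y_0$ be a bounded projection, and take $a$ from Lemma 12. Consider the smooth map
$$(s,b)\longmapsto\big(Db+\sqrt2\,s\,\mathrm{pr}(b\wedge b)^+,\ \mathbf m(b)\big)$$
from $\mathbb R\times\mathcal X$ to $\mathcal Y_0\times(\Lambda^+\otimes\mathfrak z)^*$. It vanishes at $(0,a)$. By Lemma 12, its $b$-derivative there has a bounded right inverse. The implicit function theorem gives zeros $(s,b_s)$ with $b_s\to a$ as $s\to0$.

Since $\mathbf m(b_s)=0$, the projection fixes $(b_s\wedge b_s)^+$. So $A+sb_s$ is ASD.

*Step 3: these solutions have no parallel sections.* Suppose that, along a sequence of nonzero $s\to0$, the connection $A+sb_s$ has a parallel adjoint section $u$ with $|u|=1$. Then $d_Au=-s[b_s,u]\in L^2$. By (6.2), $u=z+u_0$ with $z\in\mathfrak z$, $u_0\in\dot H$ and $\|u_0\|_{L^4}=O(s)$. Necessarily $|z|=1$.

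The form $[a,z]\in H_A$ is orthogonal to $d_Au=d_Au_0$. Hence
$$0=\langle[b_s,z+u_0],[a,z]\rangle=\|[a,z]\|_{L^2}^2+o(1).$$
This contradicts Lemma 12.

Fix a small $s\ne0$ with $\|sb_s\|_4<\delta$. Parallel sections on increasing balls form a decreasing family of finite-dimensional spaces. So $A+sb_s$ has no nonzero parallel section on some ball $U_0$. By Rellich's theorem, $\lambda(A+sb_s,0)>0$; call this number $4\nu$. Finally, approximate $sb_s$ in $\mathcal X$ using Step 1. ∎

**Proposition 14.** *On $\mathbb R^4$, every ASD connection with $\sup N(F_A)<d$ satisfies $\dim_A(\mathcal M_d:\Gamma)\ge4h^\vee\rho(A)$.*

*Proof.* We may assume $\rho(A)>0$. Choose an ergodic measure $\mu$ on the orbit closure with $\int e\,d\mu=\rho(A)$, and a generic point $A_*$ of its support. Then $\rho(A_*)>0$, and $A_*$ is Liouville by Lemma 11.

Fix a small $\delta>0$ and apply Lemma 13 to $A_*$. This fixes $U_0$ and $\nu$. Take $\varepsilon$ small in terms of $U_0$, $\nu$ and $\delta$, and let $b$ be the resulting form.

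*A barrier.* Choose a nonzero continuous compactly supported $\zeta\ge0$ that strictly exceeds $|F^+(A_*+b)|$ on $\operatorname{supp}b$, with $\|\zeta\|_{L^1}+\|\zeta\|_{L^\infty}\le C\varepsilon$. Put
$$m=\frac{2\int\zeta}{\operatorname{vol}U_0},\qquad v=\Delta^{-1}(\zeta-m1_{U_0}).$$
Then $|v|\le C\varepsilon$, and $v$ is asymptotic to a negative multiple of $|x|^{-2}$.

Choose a sphere enclosing $U_0$ and $\operatorname{supp}\zeta$ on which $v<-\delta'$, for some $\delta'>0$. Put $w=v+\delta'$ inside the sphere and $w=\min(v+\delta',0)$ outside. Then $w$ is Lipschitz and compactly supported, $|w|\le C\varepsilon$, and $\Delta w\ge\zeta-m1_{U_0}$.

*Inserting anchors.* There is an open neighbourhood $\mathcal O$ of $A_*$ such that $b$ can be transplanted to each $A'\in\mathcal O$ with
$$\|b\|_4<\delta,\quad\lambda(A'+b,0)>3\nu,\quad\|F^+(A'+b)\|_3<\varepsilon,\quad|F^+(A'+b)|\le\zeta.$$
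Take $R>\operatorname{diam}U$ so that the ball of radius $R$ contains $U_0$ and the supports of $b$ and $w$. Let $Y$ be a maximal $3R$-separated subset of $\{y\in\mathbb Z^4:y^*A\in\mathcal O\}$. Add a transplanted copy of $b$ to $A$ at each $y\in Y$, and call the result $B$.

The points of $Y$ are anchors of $B$. By (5.2), $\|F_B^+\|_{\rm II}\le C(U_0,\nu)\varepsilon$. For small $\varepsilon$, Lemma 9 with $\alpha=0$ gives an ASD connection $\tilde A$ with
$$\|\tilde A-A\|_4\le2\delta,\qquad\lambda(\tilde A,y)\ge2\nu\quad(y\in Y).$$
For small $\delta$ we still have $\sup N(F_{\tilde A})<d$.

*The new measure.* Since $A_*$ is generic and lies in the orbit closure of $A$, the empirical measures of $A$ on suitable translates of $[-n,n]^4$ converge to $\mu$. Along a subsequence, those of $\tilde A$ on the same sets converge to an invariant measure $\tilde\mu$. It satisfies $\int e\,d\tilde\mu\ge\rho(A)-C\delta$, with $C$ independent of $U_0$ and $\nu$.

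Let $\mathcal O_L$ be the open set of $A'$ with $y^*A'\in\mathcal O$ for some $|y|\le L$. Let $\mathcal C_L$ be the closed set of $A'$ with $\lambda(A',y)\ge2\nu$ for some $|y|\le L+3R$. By maximality of $Y$, if $x^*A\in\mathcal O_L$ then $x^*\tilde A\in\mathcal C_L$. Hence $\tilde\mu(\mathcal C_L)\ge\mu(\mathcal O_L)$, and the right side tends to $1$ by ergodicity.

Thus $\tilde\mu$-almost every connection has an anchor. Proposition 10 gives
$$\dim_{\tilde A}(\mathcal M_d:\Gamma)\ge4h^\vee(\rho(A)-C\delta).$$
For fixed $\varrho$ and small $\delta$, we have $\mathbf B_{\varrho/2}(\tilde A)\subset\mathbf B_\varrho(A)$. Let $\delta\to0$ and then $\varrho\to0$. ∎

## 7. Proofs of the theorems

**Theorem C.** In case (P), the lower bound is Proposition 10 applied to a measure with $\int e\,d\mu=\rho(A)$. In case (E), it is Proposition 14.

For the upper bound, let $Z_\varrho$ be the closed invariant set generated by $\mathbf B_\varrho(A)$. By (2.1) and the uniform continuity of $e$, every invariant probability measure on $Z_\varrho$ satisfies $\int e\le\rho(A)+o(1)$ as $\varrho\to0$. Apply Proposition 3 to $Z_\varrho$. ∎

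**Theorem B.** Proposition 3 with $Z=\mathcal M_d$ gives the upper bound. Indeed, a maximizing ergodic measure is carried by the orbit closure of a single connection, so its mean energy is at most $\rho(d)$.

The mean dimension is at least every local mean dimension. So Theorem C gives the lower bound $\operatorname{ind}(\rho(d'))$ for each $d'<d$. The monotone function $\rho$ has at most countably many discontinuities. ∎

**Theorem A.** The argument just given proves the same two inequalities in case (E), where $\chi(M)=\sigma(M)=0$. Pull-back by $x\mapsto tx$ multiplies the curvature bound by $t^2$ and the energy density by $t^4$. So $\rho(d)=\rho(1)d^2$ is continuous, and the two bounds agree.

For the Euclidean norm, clearly $\rho(d)\le d^2/8\pi^2$. Take $\xi\in\mathfrak g$ with $2|\xi|^2=d^2$. The connection
$$A=\xi\,(x_1\,dx_2-x_3\,dx_4)$$
is ASD and has $|F_A|\equiv d$. Hence $\rho(d)=d^2/8\pi^2$, and the mean dimension is $h^\vee d^2/2\pi^2$. ∎
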